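\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newenvironment{proof}{\medskip\noindent{\em Proof:}}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}

\title{Return to equilibrium and tunnel effect for the
Kramers-Fokker-Planck operator with a general potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: The first part of this paper gives a spectral
expansion of the Kramers-Fokker-Planck semigroup which is valid for every
smooth potential, every temperature and every friction $\gamma$. For
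$\alpha<\gamma/2$, the spectral projections below $\alpha$ have norm at most
$\gamma/(\gamma-2\alpha)$, and the remainder is at most this constant times
$e^{-\alpha t}$. The constant and the range of $\alpha$ are optimal. The
second part identifies the rates in the expansion at low temperature. With no
assumption on the critical points, all the small eigenvalues are asymptotic
to those of a Witten Laplacian weighted by Kramers' factor. We also obtain the
expansion for chains of oscillators.

\tableofcontents

\section{Introduction and statement of the main results}

This paper is concerned with the behavior for large $t$ of $e^{-tP/h}$, where
\begin{equation}\label{P}
P=y\cdot h\partial_x-V'(x)\cdot h\partial_y
+\frac{\gamma}{2}(-h\partial_y+y)\cdot(h\partial_y+y),\qquad x,y\in\R^n,
\end{equation}
is the Kramers-Fokker-Planck operator, with potential
$V\in C^\infty(\R^n;\R)$, friction $\gamma>0$ and temperature $h/2>0$. For
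every such $V$, the closure of $P$ from $C_0^\infty(\R^{2n})$ is m-accretive
in $L^2$ \cite[Proposition 5.5]{HN}. We denote it by $P$ as well.

H\'erau, Hitrik and Sj\"ostrand \cite{HHS2} considered a Morse function $V$
such that
\begin{equation}\label{old}
\partial^\beta V={\cal O}(1),\quad|\beta|\ge2,\qquad
|V'(x)|\ge1/C,\quad|x|\ge C,
\end{equation}
whose critical points are two local minima and one saddle point of index one.
For small $h$, the operator $P$ then has two eigenvalues of size $o(h)$,
namely $\mu_0=0$ and an exponentially small $\mu_1>0$ \cite{HHS1}. The main
theorem of \cite{HHS2} states that their spectral projections satisfy
\begin{equation}\label{oldthm}
\Pi_j={\cal O}(1),\qquad
e^{-tP/h}=\Pi_0+e^{-t\mu_1/h}\Pi_1+{\cal O}(1)e^{-t/C},
\end{equation}
uniformly for $t\ge0$ and $h\to0$.

In \cite{HHS3} the same authors treated Morse functions with any finite
number of wells. They used the symmetry
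\begin{equation}\label{J}
P^*=JPJ,\qquad Ju(x,y)=u(x,-y),
\end{equation}
and showed that the Hermitian form $(Ju|v)$ is positive on the spectral
subspace of the small eigenvalues, which are therefore real. Bony, Le Peutrec
and Michel \cite{BLM} proved Eyring-Kramers formulas and an expansion of the
semigroup for a wide class of Fokker-Planck operators, again in the Morse
case. Delande \cite{De} localized the small eigenvalues when the critical
points have monomial normal forms, and obtained sharp asymptotics for
degenerate kinetic coefficients when $V$ is a Morse function. Nier, Sang and
White \cite{NSW} allowed potentials with finitely many critical values on a
closed manifold, with a friction that is large in terms of $h$.

In these works the expansion of the semigroup is asymptotic, it rests on a
gap above finitely many small eigenvalues, and its constants are not
explicit. Our first result needs no gap, no small parameter and no hypothesis
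on $V$. Put
\[
L=P/h,\qquad M(\alpha)=\frac{\gamma}{\gamma-2\alpha},\quad\alpha<\gamma/2 .
\]

\begin{theo}\label{T1}
Let $V\in C^\infty(\R^n;\R)$, $h>0$ and $\gamma>0$ be arbitrary. The spectrum
of $L$ in $\Re z<\gamma/2$ is real, and $L$ has a spectral measure $E$ on
$[0,\gamma/2)$ in the following sense. For $0\le\alpha<\gamma/2$, $E$ is a
projection valued measure on $[0,\alpha]$ commuting with $L$, and the
restriction of $L$ to $\Ran E([0,\alpha])$ is selfadjoint for an equivalent
scalar product, with spectral measure $E$. At an isolated point of the
spectrum, $E$ gives the Riesz projection. For all such $\alpha$, all Borel
sets $\Omega\subset[0,\alpha]$ and all $t\ge0$,
\begin{equation}\label{m1}
\norm{E(\Omega)}\le M(\alpha),
\end{equation}
\begin{equation}\label{m2}
e^{-tL}=\int_{[0,\alpha)}e^{-t\lambda}\,dE(\lambda)+R_\alpha(t),\qquad
\norm{R_\alpha(t)}\le M(\alpha)e^{-\alpha t}.
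\end{equation}
If $\alpha\le\beta\le\gamma/2$ and $L$ has no spectrum in $[\alpha,\beta)$,
then also
\begin{equation}\label{m3}
\norm{R_\alpha(t)}\le(M(\alpha)+\gamma t)e^{-\beta t}.
\end{equation}
\end{theo}

Quadratic potentials show that $M(\alpha)$ cannot be lowered in (\ref{m1}) or
(\ref{m2}) for any $\alpha$, that the coefficient of $t$ in (\ref{m3}) is
optimal, and that the threshold $\gamma/2$ cannot be raised. See section 3.

The new assertions in Theorem \ref{T1} are the estimates
(\ref{m1})--(\ref{m3}). The qualitative part follows a known pattern: local
spectral functions for selfadjoint operators in Krein spaces are constructed
by Langer, Langer, Markus and Tretter \cite{LLMT}. Recently Sun \cite{Su}
combined (\ref{J}) with the dissipation on odd functions to bound the
resolvent in a strip along the imaginary axis, for every smooth $V$. Lemma
\ref{Lres} below is an abstract form of that argument.

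In the double well case, (\ref{oldthm}) takes the following sharp form.

\begin{cor}\label{C1}
Let $V$ be as in {\rm(\ref{oldthm})} and let $h$ be small. Let $\rho h$ be the
least real part of an eigenvalue of $P$ other than $\mu_0,\mu_1$, so that
$\rho\le\gamma/2+o(1)$. With $M_1=M(\mu_1/h)=1+{\cal O}(\mu_1/h)$, we have
\[
\norm{\Pi_0}=1,\qquad\norm{\Pi_1}\le M_1,\qquad
\norm{e^{-tP/h}-\Pi_0}\le M_1e^{-t\mu_1/h}.
\]
The remainder $R(t)=e^{-tP/h}-\Pi_0-e^{-t\mu_1/h}\Pi_1$ satisfies
\[
e^{-\rho t}\le\norm{R(t)}\le(M_1+\gamma t)e^{-t\min(\rho,\gamma/2)},
\]
and $\norm{R(t)}\le M(\rho)e^{-\rho t}$ if $\rho<\gamma/2$.
\end{cor}

It remains to find the rates in (\ref{m2}) when $V$ is not a Morse function.
For this we fix $\gamma$ and assume only that
\begin{equation}\label{H}
|V'(x)|\ge1/C,\qquad|V''(x)|\le C|V'(x)|^2,\qquad|x|\ge C .
\end{equation}
This is weaker than (\ref{old}) and allows, for instance, $V=(x^2-1)^2$. The
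critical points need not be isolated. Let $\Sigma$ be the compact set of
critical points where $V''$ is not positive definite and has at most one
negative eigenvalue, counted with multiplicity. For $x\in\Sigma$, let
$-\kappa(x)\le0$ be the least eigenvalue of $V''(x)$. Choose any continuous
function $\sigma>0$ on $\R^n$, constant outside a compact set, such that
\begin{equation}\label{sigma}
\sigma(x)=\frac{2}{\gamma+\sqrt{\gamma^2+4\kappa(x)}},\qquad x\in\Sigma .
\end{equation}
Let $\lambda_0\le\lambda_1\le\dots$ be the min-max values of the weighted
Witten Laplacian
\begin{equation}\label{witten}
\tfrac12(-h\partial_x+V')\cdot\sigma(x)(h\partial_x+V')
\quad\hbox{on }L^2(\R^n),
\end{equation}
defined by its quadratic form. Let $\mu_j/h$ be the infimum of the
$\alpha<\gamma/2$ for which $E([0,\alpha])$ has rank greater than $j$, or
$\gamma/2$ if there is no such $\alpha$. Where the spectrum is discrete,
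$\mu_0\le\mu_1\le\dots$ are the eigenvalues of $P$ with multiplicity.

\begin{theo}\label{T2}
Assume {\rm(\ref{H})}. For every $\eps>0$ there are $\delta,h_0>0$ such that,
for $0<h\le h_0$, the spectrum of $P$ in $\Re z<\delta h$ consists of finitely
many real semisimple eigenvalues, and
\begin{equation}\label{comp}
(1-\eps)\lambda_j\le\mu_j\le(1+\eps)\lambda_j
\quad\hbox{whenever}\quad\min(\lambda_j,\mu_j)\le\delta h .
\end{equation}
\end{theo}

The error is relative and uniform in $j$. Thus every eigenvalue of size
$o(h)$, exponentially small or not, is given to leading order by a
selfadjoint elliptic problem. If $\kappa$ is constant on $\Sigma$, we may take
$\sigma$ constant, and $\mu_j$ is asymptotic to $\sigma/2$ times the
corresponding eigenvalue of $-h^2\Delta+|V'|^2-h\Delta V$. For a single
nondegenerate saddle, $\kappa\sigma=\sqrt{\gamma^2/4+\kappa}-\gamma/2$ is the
prefactor of Kramers \cite{Kr}, as in \cite{HHS3,BLM}. If $V''\ge0$ on
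$\Sigma$, as for a quartic barrier, the overdamped value $\sigma=1/\gamma$ is
correct at every fixed friction. Inequalities between the first eigenvalues
of the two operators go back to H\'erau and Nier \cite{HeNi}, and a sharp
comparison at large friction is in \cite{NSW}.

Theorem \ref{T2} gives only the leading term, and does not cover
$\gamma\to0$. Our method also needs a symmetry like (\ref{J}), so it does not
apply to all the supersymmetric operators in \cite[Theorem 3.2]{HHS2}. For
general Fokker-Planck operators, non-real small eigenvalues and Jordan blocks
do occur \cite{BM}.

The paper is organized as follows. Section 2 establishes an abstract version
of Theorem \ref{T1}. In section 3 we apply it to (\ref{P}), prove Corollary
\ref{C1} and check optimality. Section 4 contains the proof of Theorem
\ref{T2}. In section 5 we extend Theorem \ref{T1} to the chain of oscillators
studied in \cite{HHS2}.

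\section{A semigroup estimate for operators with a symmetry}

In this section $L$ is an m-accretive operator in a complex Hilbert space,
and $T_t=e^{-tL}$. We are given a Hermitian form $[\cdot,\cdot]$ and constants
$K\ge1$, $\gamma>0$ such that, for $u,v\in{\cal D}(L)$,
\begin{equation}\label{A1}
|[u,v]|\le K\norm u\,\norm v,\qquad[Lu,v]=[u,Lv],
\end{equation}
\begin{equation}\label{A2}
2\Re(Lu|u)\ge\gamma\left(\norm u^2-[u,u]\right).
\end{equation}
Differentiating $s\mapsto[T_su,T_{t-s}v]$ gives $[T_tu,v]=[u,T_tv]$.
Differentiating $e^{\gamma t}\norm{T_tu}^2$ and using (\ref{A2}), we get
\begin{equation}\label{key}
\norm{T_tu}^2\le e^{-\gamma t}\norm u^2
+\gamma\int_0^te^{-\gamma(t-s)}[T_su,T_su]\,ds ,
\end{equation}
which extends to all $u$ by density. We shall use (\ref{key}) backwards in
time on the low part of the spectrum, and forwards in time on the rest.

\begin{lemma}\label{Lres}
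If $\Re z<\gamma/2$ and $\Im z\ne0$, then $z$ is in the resolvent set, and
\begin{equation}\label{res}
\norm{(L-z)^{-1}}\le\frac{2+K\gamma/|\Im z|}{\gamma-2\Re z}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=(L-z)u$. Since $[Lu,u]$ is real, $\Im[v,u]=-(\Im z)[u,u]$. By
(\ref{A2}),
\[
(\gamma-2\Re z)\norm u^2\le2\Re(v|u)+\gamma[u,u]
\le\left(2+\frac{K\gamma}{|\Im z|}\right)\norm v\,\norm u .
\]
Hence the connected set $\{\Re z<\gamma/2\}\setminus[0,\gamma/2)$ contains no
boundary point of the spectrum. It meets the resolvent set, so it lies in it.
\end{proof}

Let $I=(-\infty,\gamma/2)$. For $f\in C_0^\infty(I)$, choose an almost
holomorphic extension $\tilde f$ with compact support in $\Re z<\gamma/2$, and
define, as in \cite{Da} and \cite[Chapter 8]{DS},
\[
f(L)=\frac1\pi\int\bar\partial\tilde f(\zeta)(L-\zeta)^{-1}\,d^2\zeta .
\]
By (\ref{res}) and Stokes' formula, this is independent of the extension, and
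$\norm{f(L)}\le C\norm f_{C^2}$ for $f$ supported in a fixed compact set.
Also, $f(L)=0$ if $f$ vanishes near the spectrum, and $f(L)$ is the Riesz
projection of an isolated spectral point if $f$ is $1$ near that point and
$0$ near the rest of the spectrum. The resolvent identity and the
Cauchy-Pompeiu formula give, for non-real $z$ with $\Re z<\gamma/2$,
\begin{equation}\label{CP}
(L-z)^{-1}f(L)=\tilde f(z)(L-z)^{-1}
-\frac1\pi\int\frac{\bar\partial\tilde f(\zeta)}{z-\zeta}
(L-\zeta)^{-1}\,d^2\zeta .
\end{equation}
We have the rules
\begin{equation}\label{rules}
\begin{gathered}
g(L)f(L)=(gf)(L),\qquad[f(L)u,v]=[u,\bar f(L)v],\\
Lf(L)=(\lambda f)(L),\qquad T_tf(L)=f(L)T_t=(e^{-t\lambda}f)(L).
\end{gathered}
\end{equation}
The first follows by integrating (\ref{CP}) against
$\pi^{-1}\bar\partial\tilde g(z)$, the second from (\ref{A1}), the third from
$\int\bar\partial\tilde f=0$, and the last from the third by uniqueness in the
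Cauchy problem.

\begin{prop}\label{Pproj}
The calculus extends, with the rules {\rm(\ref{rules})}, to bounded Borel
functions with compact support in $I$. The projections
$E(\Omega)=1_\Omega(L)$, $\Omega\subset[0,\alpha]$, $\alpha<\gamma/2$, satisfy
\begin{equation}\label{pos}
\norm u^2\le M(\alpha)[u,u]\quad\hbox{for }u\in\Ran E(\Omega),\qquad
\norm{E(\Omega)}\le KM(\alpha).
\end{equation}
\end{prop}

\begin{proof}
Let $f\in C_0^\infty(I)$, and apply (\ref{key}) to $u=(e^{t\lambda}f)(L)w$. By
(\ref{rules}),
\[
\norm{f(L)w}^2\le\norm{(e^{-t(\gamma/2-\lambda)}f)(L)w}^2
+[(g_t|f|^2)(L)w,w],
\]
where $g_t(\lambda)=\gamma\int_0^te^{-(\gamma-2\lambda)s}ds$. As $t\to\infty$,
we have $e^{-t(\gamma/2-\lambda)}\to0$ and $g_t\to M$ in $C^2$ on compact
subsets of $I$. Therefore
\begin{equation}\label{posf}
\norm{f(L)w}^2\le[(M|f|^2)(L)w,w].
\end{equation}
Replacing $f$ by $M^{-1/2}f$, we see that $[|f|^2(L)w,w]\ge0$. If $f\ge0$ and
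the real function $\chi\in C_0^\infty(I)$ equals $1$ near its support, then
$f+\eps\chi^2=(\chi\sqrt{f+\eps})^2$. So the distribution
$f\mapsto[f(L)w,w]$ is positive. It is thus a measure $\nu_w$, carried by the
spectrum, and $\nu_w({\cal K})\le C_{\cal K}\norm w^2$ for compact
${\cal K}\subset I$. Now (\ref{posf}) reads
\begin{equation}\label{posm}
\norm{f(L)w}^2\le\int M|f|^2\,d\nu_w .
\end{equation}
Hence $f\mapsto f(L)w$ extends by continuity to $L^2(M\nu_w)$. This defines
$f(L)$ for bounded Borel $f$ with compact support. Bounded pointwise
convergence, with supports in a fixed compact set, implies strong
convergence. Linearity, the rules (\ref{rules}) and the identity
$[f(L)w,w]=\int f\,d\nu_w$ are preserved under such limits, so they hold for
Borel functions. For $u=E(\Omega)w$ we have $[u,u]=[u,w]=\nu_w(\Omega)$, and
(\ref{posm}) gives
\[
\norm u^2\le M(\alpha)[u,u]=M(\alpha)[u,w]\le KM(\alpha)\norm u\,\norm w .
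\]
This proves (\ref{pos}).
\end{proof}

In particular, $[\cdot,\cdot]$ is an equivalent scalar product on
$\Ran E([0,\alpha])$, for which $L$ is bounded and selfadjoint with spectral
measure $E$.

We turn to the remainder. Fix $0\le\alpha<\gamma/2$ and put
\[
Q=1-E([0,\alpha)),\qquad R_\alpha(t)=T_tQ,\qquad N(t)=\norm{T_tQ}.
\]
A projection in a Hilbert space, other than $0$ and $1$, has the same norm as
its complement. Thus $N(0)\le KM(\alpha)$.

\begin{prop}\label{Prem}
We have $N(t)\le KM(\alpha)e^{-\alpha t}$. If $\alpha\le\beta\le\gamma/2$ and
$L$ has no spectrum in $[\alpha,\beta)$, then
$N(t)\le K(M(\alpha)+\gamma t)e^{-\beta t}$.
\end{prop}

\begin{proof}
The first assertion is trivial for $\alpha=0$. Let $0<\alpha'<\alpha$, and
choose $\chi\in C_0^\infty((-\infty,\alpha))$ with $\tilde\chi=1$ in a complex
neighborhood of $[-1,\alpha']$. Then $Q=(1-\chi(L))Q$, and (\ref{CP}) shows
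that $(L-z)^{-1}Q$ is bounded for non-real $z$ near $[-1,\alpha']$. Using also
(\ref{res}) and the accretivity, we find that it is bounded for all non-real
$z$ with $\Re z\le\alpha'$. The norm of a resolvent blows up near the
spectrum. So the restriction of $L$ to $\Ran Q$ has no spectrum in
$\Re z\le\alpha'$, and its resolvent is bounded there. By the
Gearhart-Pr\"uss theorem \cite[Theorem V.1.11]{EN}, these two properties
imply that
\[
S:=\sup_{t\ge0}e^{\alpha't}N(t)<\infty .
\]

To bound $S$, observe that $[T_sQu,T_sQu]=[T_{2s}Qu,u]\le KN(2s)\norm u^2$.
Applying (\ref{key}) to $Qu$, we obtain
\begin{equation}\label{boot}
N(t)^2\le e^{-\gamma t}N(0)^2+K\gamma\int_0^te^{-\gamma(t-s)}N(2s)\,ds .
\end{equation}
The left hand side is quadratic in $N$ and the integral is linear. With
$\vartheta=e^{-(\gamma-2\alpha')t}\in(0,1]$, it follows that
\[
e^{2\alpha't}N(t)^2\le\vartheta N(0)^2+(1-\vartheta)KM(\alpha')S .
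\]
Hence $S^2\le\max(N(0)^2,KM(\alpha')S)$, and $S\le KM(\alpha)$. Letting
$\alpha'\to\alpha$ proves the first assertion.

For the second, put $m(t)=e^{\beta t}N(t)$, $\varphi(t)=K(M(\alpha)+\gamma t)$
and $S'=\sup m/\varphi$. The projection $Q$ does not change if $\alpha$ is
replaced by $\beta'\in[\alpha,\beta]$, $\beta'<\gamma/2$. Apply the first
assertion with $\beta'=\beta$ if $\beta<\gamma/2$, and with $\beta'=\beta-1/t$
for large $t$ otherwise. This shows that $S'<\infty$. By (\ref{boot}),
\begin{align*}
m(t)^2&\le N(0)^2+K\gamma\int_0^tm(2s)\,ds\\
&\le K^2M(\alpha)^2+S'K^2\left(\gamma M(\alpha)t+\gamma^2t^2\right)
\le\max(1,S')\varphi(t)^2 .
\end{align*}
Thus $S'^2\le\max(1,S')$, and $S'\le1$.
\end{proof}

Together, these results prove the following theorem.

\begin{theo}\label{Tabs}
Let $L$ be m-accretive and satisfy {\rm(\ref{A1})}, {\rm(\ref{A2})}. Then the
conclusions of Theorem {\rm\ref{T1}} hold, with the upper bounds in
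{\rm(\ref{m1})--(\ref{m3})} multiplied by $K$.
\end{theo}

\section{Return to equilibrium and the double well case}

We now take $L=P/h$ with $P$ as in (\ref{P}). In terms of
\begin{equation}\label{ab}
a_j=(2h)^{-1/2}(h\partial_{x_j}+\partial_{x_j}V),\qquad
b_j=(2h)^{-1/2}(h\partial_{y_j}+y_j),
\end{equation}
we have
\begin{equation}\label{Lab}
L=b^*\cdot a-b\cdot a^*+\gamma\,b^*\cdot b .
\end{equation}
The commutator of $a_j$ and $a_k^*$ is $V''_{jk}$, that of $b_j$ and $b_k^*$
is $\delta_{jk}$, and the $a_j$ commute with each other.

The operator $JLJ$ is m-accretive and is the closure of the formal adjoint of
$L$. It is contained in the accretive operator $L^*$, so the two are equal.
This gives (\ref{J}), and shows that
\begin{equation}\label{dom}
{\cal D}(L)=\{u\in L^2;\ Lu\in L^2\hbox{ in the sense of distributions}\}.
\end{equation}
Let $e_0(y)=(\pi h)^{-n/4}e^{-y^2/2h}$, and let $\Pi$ be the orthogonal
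projection onto the functions $f(x)e_0(y)$. Since $b^*\cdot b\ge1-\Pi$,
\begin{equation}\label{coer}
\Re(Lu|u)\ge\gamma\norm{(1-\Pi)u}^2,
\end{equation}
first on $C_0^\infty$ and then on ${\cal D}(L)$. Put $[u,v]=(Ju|v)$. As
$J\Pi=\Pi J=\Pi$, we have $\norm u^2-[u,u]\le2\norm{(1-\Pi)u}^2$. Thus
(\ref{A1}) and (\ref{A2}) hold with $K=1$, and Theorem \ref{T1} follows from
Theorem \ref{Tabs}.

\medskip
To check optimality, let $V=\omega^2x^2/2$ and $G=e^{-(V+y^2/2)/h}$. The
functions $\omega x_1G$ and $y_1G$ are orthogonal and have the same norm. They
span an invariant plane, on which
\begin{equation}\label{mat}
L=\begin{pmatrix}0&-\omega\\ \omega&\gamma\end{pmatrix},\qquad
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}
Given $0<\alpha<\gamma/2$, take $\omega^2=\alpha(\gamma-\alpha)$. The
eigenvalues are $\alpha$ and $\gamma-\alpha$, and $v=(\omega,-\alpha)$ is an
eigenvector for $\alpha$. Its spectral projection $[\cdot,v]v/[v,v]$ has norm
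\[
\frac{\omega^2+\alpha^2}{\omega^2-\alpha^2}=M(\alpha).
\]
So (\ref{m1}) is an equality for $\Omega=\{\alpha\}$. Since $E([0,\alpha))$
vanishes on the plane, also $e^{\alpha t}\norm{R_\alpha(t)}\to M(\alpha)$ as
$t\to\infty$.

For $\omega=\gamma/2$, the spectrum of $L$ is $\{0,\gamma/2,\gamma,\dots\}$
\cite[Section 13]{HSS}, so (\ref{m3}) applies with $0<\alpha<\beta=\gamma/2$.
On the plane, $L-\gamma/2$ is nilpotent with norm $\gamma$. Hence
$e^{\gamma t/2}\norm{R_\alpha(t)}\ge\gamma t-1$. Finally, for
$\omega>\gamma/2$, the eigenvalues of (\ref{mat}) are non-real and have real
part $\gamma/2$.

\medskip
We next prove Corollary \ref{C1}. By \cite[Proposition 7.2 and Theorem
8.3]{HHS1}, for fixed $B$ and small $h$ the spectrum of $L$ in $\Re z<B$ is
discrete, and converges with multiplicities to that of the quadratic
approximations at the critical points. In particular $\rho\ge1/C$. At a local
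minimum, the approximation has the eigenvalues of (\ref{mat}), with
$\omega^2$ an eigenvalue of $V''$. One of them has real part in
$(0,\gamma/2]$, so $\rho\le\gamma/2+o(1)$. The bounds on $\Pi_0$ and $\Pi_1$
are (\ref{m1}), and the bound on $e^{-tP/h}-\Pi_0$ is (\ref{m2}) with
$\alpha=\mu_1/h$. The upper bounds on $R(t)$ are (\ref{m3}) with
$\alpha\downarrow\mu_1/h$, $\beta=\min(\rho,\gamma/2)$, and (\ref{m2}) with
$\alpha=\rho$. For the lower bound, apply $R(t)$ to an eigenfunction whose
eigenvalue has real part $\rho h$.

\section{Tunnel effect for a general potential}

In this section we prove Theorem \ref{T2}. We assume (\ref{H}) and take $h$
small. The plan is to lift the low lying spectral subspace of (\ref{witten})
to phase space, and then to compare the two resolvents.

Let $\sigma_0$ be the function chosen in (\ref{sigma}). From now on $\sigma$
denotes its convolution with a nonnegative mollifier at scale $h^{1/4}$. Then
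$\sigma\to\sigma_0$ uniformly, so this changes the $\lambda_j$ by a factor
$1+o(1)$, uniformly in $j$. Also,
$h^{|\beta|/2}\partial^\beta\sigma\to0$ uniformly for $\beta\ne0$. The
commutator of $a_j$ or $a_j^*$ with a function $\psi(x)$ is
$\pm(h/2)^{1/2}\partial_j\psi$. Consequently all iterated commutators with
$\sigma^{\pm1}$ tend to zero uniformly, and those with a fixed smooth
function tend to zero locally uniformly. Put
\begin{equation}\label{W}
W_0=a^*\cdot a,\qquad W=a^*\cdot\sigma a=\sigma W_0-(h/2)^{1/2}\sigma'\cdot a .
\end{equation}
The min-max values of $W$ are $\lambda_j/h$.

\subsection{The low lying spectral subspace of $W$}

For a function $f(x)$, let $f_k$ be the symmetric tensor with components
$a_{j_1}\cdots a_{j_k}f$. Scalar operators act on tensors componentwise, and
$V''_{(i)}$ is the matrix $V''$ acting on the $i$th index. For $v$ smooth with
compact support,
\begin{equation}\label{astar}
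\norm{a_j^*v}^2=\norm{a_jv}^2+(V''_{jj}v|v).
\end{equation}
For $v$ smooth and $\psi\in C_0^\infty$ real, we have the localization formula
\begin{equation}\label{IMS}
\norm{a(\psi v)}^2=\Re(\psi^2W_0v|v)+\frac h2\norm{\,|\psi'|v}^2 .
\end{equation}
By (\ref{H}), $|V''|\le C(1+|V'|^2)$ on $\R^n$. Since
$W_0\ge|V'|^2/2h-\Delta V/2$, it follows that
\begin{equation}\label{conf}
\norm{\,|V'|v}^2\le Ch\left(\norm{av}^2+\norm v^2\right),\qquad
v\in C_0^\infty .
\end{equation}
For $f\in C_0^\infty$ we have $\norm{W_0f}^2=\norm{f_2}^2+(V''f_1|f_1)$.
Combining this with (\ref{conf}) for $v=f_1$, and with (\ref{W}), we get
\begin{equation}\label{glob}
\norm{f_2}+h^{-1/2}\norm{\,|V'|f_1}\le C\left(\norm{Wf}+\norm{f_1}\right).
\end{equation}
The nonnegative Schr\"odinger operator $W_0$ is essentially selfadjoint on
$C_0^\infty$, and ${\cal D}(W)\subset{\cal D}(W_0)$ by (\ref{W}). So
(\ref{glob}) holds on ${\cal D}(W)$.

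Put $q=(1-\gamma\sigma)/\sigma^2$, and let $q_0$ be its uniform limit.
Condition (\ref{sigma}) says that $q_0=\kappa$ on $\Sigma$. Fix
$\theta\in(0,1)$ with $1-\gamma\inf\sigma_0\le\theta$.

\begin{lemma}\label{Llow}
Let $h\to0$ and $\delta\to0$ along a sequence, and let
$f\in\Ran1_{[0,\delta]}(W)$ with $\norm{f_1}=1$. Then $f_1,f_2\to0$ in
$L^2(|x|\ge r_0)$, where $r_0$ depends only on $V$. For each $k\ge1$, $f_k$ is
bounded in $L^2_{\rm loc}$, and
\begin{equation}\label{eig}
W_0f_k-kqf_k\to0\quad\hbox{in }L^2_{\rm loc}.
\end{equation}
For $\chi\in C_0^\infty(\R^n;[0,1])$, and with $C$ independent of $k$,
\begin{equation}\label{growth}
\limsup\norm{\chi\sigma^kf_k}^2\le C(k-1)!\,\theta^{k-1}.
\end{equation}
\end{lemma}

\begin{proof}
{\it Local bounds.} The elements of $F=\Ran1_{[0,1]}(W)$ are smooth by
elliptic regularity, and $WF\subset F$. For $\delta\le1$ the spectral theorem
gives
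\begin{equation}\label{Wf}
\norm{Wf}+\norm{(Wf)_1}\le C\delta^{1/2}\norm{f_1},\qquad
f\in\Ran1_{[0,\delta]}(W).
\end{equation}
From $a_jW_0=W_0a_j+\sum_lV''_{jl}a_l$ and (\ref{W}), we obtain for $k\ge1$
\begin{equation}\label{comm}
W_0f_k+\sum_{i=1}^kV''_{(i)}f_k
=\sum_{l=0}^k{\cal O}(1)(Wf)_l+\sum_{l=1}^{k+1}o(1)f_l .
\end{equation}
The coefficients on the right are matrix valued functions, estimated locally
uniformly. For $k=1$ they involve only $\sigma$ and are estimated uniformly.

We claim that $\norm{f_k}_{L^2({\cal K})}\le C_{k,{\cal K}}\norm{f_1}$ for all
$f\in F$ and compact ${\cal K}$. Suppose that this holds for the orders
$1,\dots,k$. It then applies to $Wf$ also. When $\norm{f_1}\le1$,
(\ref{IMS}), (\ref{Wf}) and (\ref{comm}) give
$\norm{\psi f_{k+1}}^2\le C+C\norm{\psi f_{k+1}}$, and the claim follows by
induction. For the sequence in the lemma, the right hand side of (\ref{comm})
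therefore tends to zero in $L^2_{\rm loc}$.

\smallskip
{\it Concentration.} By (\ref{glob}), $\norm{f_2}={\cal O}(1)$ and
$\norm{\,|V'|f_1}\to0$. Hence $W_0f_1+V''f_1\to0$ in $L^2(\R^n)$, and
(\ref{IMS}) gives
\begin{equation}\label{en}
\norm{a(\psi f_1)}^2+(V''\psi f_1|\psi f_1)\to0
\end{equation}
for fixed real $\psi\in C_0^\infty$. Since $f_1$, $f_2$ and $|V''|^{1/2}f_1$
are in $L^2$, truncation extends (\ref{IMS}) for $v=f_1$, and hence
(\ref{en}), to smooth $\psi$ which are constant near infinity. By (\ref{H}),
$(1+|V''|^{1/2})f_1\to0$ in $L^2(|x|\ge C)$. Taking $\psi$ supported in that
region, we conclude that $f_2\to0$ in $L^2(|x|\ge C+1)$.

Let $\tau(x)$ be the sum of the absolute values of the negative eigenvalues
of $V''(x)$, so that $V''+\tau\ge0$. Let $v$ be supported in a ball with
center $x_*$, on which $|V''-V''(x_*)|\le\eta$. Diagonalize $V''(x_*)$ by a
rotation. By (\ref{astar}), $\norm{a_jv}^2\ge-(V''_{jj}v|v)$, and summing over
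the negative directions gives
\[
\norm{av}^2\ge(\tau(x_*)-n\eta)\norm v^2\ge((\tau-2n\eta)v|v).
\]
Insert this into (\ref{en}), and sum over a finite quadratic partition of
unity on ${\cal K}$ subordinate to such balls. Since $\eta$ is arbitrary,
\[
\int_{\cal K}\langle Hf_1,f_1\rangle\,dx\to0,\qquad H:=V''+\tau+|V'|^2\ge0 .
\]
If $H(x)\xi=0$ with $\xi\ne0$, then $V'(x)=0$ and $V''(x)\xi=-\tau(x)\xi$.
This forces $x\in\Sigma$ and $\tau(x)=\kappa(x)=q_0(x)$. So $V''+q_0$ vanishes
on the kernel of $H$. By compactness, for every $\eta>0$,
\[
|(V''+q_0)\xi|^2\le\eta|\xi|^2+C_\eta\langle H\xi,\xi\rangle
\quad\hbox{on }{\cal K}.
\]
This proves the case $k=1$ of
\begin{equation}\label{pol}
(V''_{(1)}+q)f_k\to0\quad\hbox{in }L^2_{\rm loc}.
\end{equation}

\smallskip
{\it Higher orders.} Assume (\ref{pol}) for some $k$, and let
$v=\psi(V''_{(1)}+q)f_k$ with $\psi\in C_0^\infty$. By the local bounds,
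$a_jv$ and $a_j^2v$ are bounded in $L^2$, and so is $a_j^*a_jv$ by
(\ref{astar}). Thus $\norm{a_jv}^2=(a_j^*a_jv|v)\to0$. The commutators tend to
zero, so (\ref{pol}) follows for $k+1$. By symmetry of $f_k$, (\ref{pol})
holds for every index, and (\ref{comm}) gives (\ref{eig}).

Finally, (\ref{IMS}) with $\psi=\chi\sigma^{k+1}$ and (\ref{eig}) yield
\begin{align*}
\norm{\chi\sigma^{k+1}f_{k+1}}^2
&=k\left((1-\gamma\sigma)\chi\sigma^kf_k\,|\,\chi\sigma^kf_k\right)+o(1)\\
&\le k\theta\norm{\chi\sigma^kf_k}^2+o(1),
\end{align*}
which implies (\ref{growth}).
\end{proof}

\subsection{Quasimodes}

We identify $f(x)$ with $f(x)e_0(y)$. The quasimodes below are truncated
Hermite expansions in $y$, a classical device for this equation \cite{Ri}.
Their coefficients are modeled on Kramers' solution at a parabolic barrier.
The two-term version plays the role of the auxiliary operator in hypocoercive
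estimates \cite{HeNi,DMS}.

\begin{prop}\label{Pquasi}
For $f\in{\cal D}(W)$ and $0<s\le1$ there is $u\in{\cal D}(L)$ with
\begin{equation}\label{quasi}
\Pi u=f,\qquad(L+s)u=(W+s)f+r,\qquad\Pi r=0,
\end{equation}
and $\norm r\le C(\norm{f_1}+\norm{Wf})$. For every $\eps>0$ there are
$\delta,h_0>0$ such that, if $h\le h_0$, $s\le\delta$ and
$f\in\Ran1_{[0,\delta]}(W)$, we can achieve {\rm(\ref{quasi})} with
$\norm r\le\eps\norm{f_1}$.
\end{prop}

\begin{proof}
For a $k$-tensor $v(x)$, put
\[
I_k(v)=\frac1{k!}\sum v_{j_1\dots j_k}(x)\,b_{j_1}^*\cdots b_{j_k}^*e_0(y).
\]
The ranges of the $I_k$ are mutually orthogonal, and
$\norm{I_k(v)}^2\le\norm v^2/k!$. If $u=\sum_kI_k(u_k)$ is a finite sum with
symmetric $u_k$, then (\ref{Lab}) gives $Lu=\sum_kI_k(v_k)$, where
\begin{equation}\label{vk}
v_k=k\,a\otimes u_{k-1}+\gamma ku_k-a^*\cdot u_{k+1},
\end{equation}
and the dot contracts one index. We always take $u_0=f$ and
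$u_1=-\sigma f_1$. Then $v_0=Wf$, and (\ref{quasi}) holds with
$r=\sum_{k\ge1}I_k(v_k+su_k)$. By (\ref{dom}), $u\in{\cal D}(L)$ as soon as
all $u_k,v_k$ are in $L^2$.

For the first assertion let $u_k=0$ for $k\ge2$. Then
$v_1=(1-\gamma\sigma)f_1$ and $v_2=-2a\otimes(\sigma f_1)$, and the bound
follows from (\ref{glob}).

For the second, fix $\chi\in C_0^\infty(\R^n;[0,1])$ equal to $1$ on
$|x|\le r_0$, and an integer $m\ge3$. Let $u_k=\chi(-\sigma)^kf_k$ for
$2\le k\le m$, and $u_k=0$ for $k>m$. Consider a sequence as in Lemma
\ref{Llow}, with $s\le\delta$. The commutator terms in (\ref{vk}) tend to zero
in $L^2$, as do $(1-\chi)f_1$, $(1-\chi)f_2$ and $su_k$ for $k\ge1$. Since
$a^*\cdot f_{k+1}=W_0f_k$, (\ref{eig}) gives, modulo $o(1)$ in $L^2(\R^n)$,
\begin{align*}
v_k&=k\chi(-\sigma)^{k-1}(1-\gamma\sigma-\sigma^2q)f_k=0,\qquad1\le k<m,\\
v_m&=m\chi(-\sigma)^{m-1}(1-\gamma\sigma)f_m,\\
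v_{m+1}&=(m+1)\chi(-\sigma)^mf_{m+1}.
\end{align*}
By (\ref{growth}), $\limsup\norm r^2\le Cm\theta^m$, with $C$ independent of
$m$. Choose $m$ with $Cm\theta^m<\eps^2$. If the assertion failed for all
$\delta,h_0$, there would be such a sequence with $\norm r>\eps$, a
contradiction. (If $f_1=0$, then $r=0$.)
\end{proof}

\subsection{Comparison of the eigenvalues}

For $g\in\Ran\Pi\simeq L^2(\R^n)$ and $0<s\le1$, put
\[
A(g)=((L+s)^{-1}g|g),\qquad B(g)=((W+s)^{-1}g|g).
\]
Let $v=(L+s)^{-1}g$. Since $Jg=g$, the number $A(g)=[v,g]$ is real, and by
(\ref{coer}),
\[
A(g)=\Re(v|(L+s)v)\ge\gamma\norm{(1-\Pi)v}^2 .
\]
In particular $A^{1/2}$ is a seminorm. Let $f=(W+s)^{-1}g$, and let $u,r$
satisfy (\ref{quasi}). Then
\[
B(g)=[u,g]=[u,(L+s)v]=[g+r,v]=A(g)+[r,(1-\Pi)v].
\]
Thus $|A(g)-B(g)|\le\norm r(A(g)/\gamma)^{1/2}$, and consequently
\begin{equation}\label{AB0}
|A(g)^{1/2}-B(g)^{1/2}|\le\gamma^{-1/2}\norm r .
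\end{equation}
Note that $\norm{f_1}^2\le CB(g)$ and $\norm{Wf}\le\norm g$.

Fix a small $\eps>0$, take $\delta,h_0$ from Proposition \ref{Pquasi}, and let
$h\le h_0$, $s\le\delta$. Write $g=g'+g''$ with $g'=1_{[0,\delta]}(W)g$. For
$g'$, the right hand side of (\ref{AB0}) is at most $C\eps B(g)^{1/2}$. For
$g''$ we have $B(g'')\le\norm g^2/\delta$, and the first part of the
proposition gives $A(g'')\le C_\eps\norm g^2$. By the triangle inequality for
both seminorms,
\begin{equation}\label{AB}
|A(g)^{1/2}-B(g)^{1/2}|\le C\eps B(g)^{1/2}+C_\eps\norm g .
\end{equation}
Here and below, the constants are independent of $h$, $s$ and $j$, and $C$ is
independent of $\eps$.

For a bounded nonnegative form $D$, put
\[
s_j(D)=\sup_{\dim F=j+1}\ \inf_{g\in F,\ \norm g=1}D(g)^{1/2}.
\]
With $w_j=\lambda_j/h$ we have $s_j(B)=(w_j+s)^{-1/2}$. We shall relate
$s_j(A)$ in the same way to $\ell_j=\mu_j/h$.

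Let $E_\eps=E([0,\eps))$, and equip ${\cal H}_\eps=\Ran E_\eps$ with the scalar
product $[\cdot,\cdot]$. Integrating (\ref{m2}) against $e^{-st}$ gives
$\norm{(L+s)^{-1}(1-E_\eps)}\le M(\eps)/\eps$. Hence
\begin{equation}\label{A0}
|A(g)^{1/2}-A_0(g)^{1/2}|\le C_\eps\norm g,\qquad
A_0(g):=[(L+s)^{-1}E_\eps g,E_\eps g].
\end{equation}
Let $\Gamma:{\cal H}_\eps\to\Ran\Pi$ be the restriction of $\Pi$. Its adjoint
is $\Gamma^*g=E_\eps g$, because $[u,E_\eps g]=[u,g]=(\Pi u|g)$. For
$u\in{\cal H}_\eps$, (\ref{pos}) and (\ref{coer}) give
\[
[u,u]\le\norm u^2\le M(\eps)[u,u],\qquad
\gamma\norm{(1-\Pi)u}^2\le\norm{Lu}\,\norm u\le\eps M(\eps)[u,u].
\]
So $\Gamma^*\Gamma=1+{\cal O}(\eps)$ on ${\cal H}_\eps$. Now $A_0$ is the form
of $\Gamma(L+s)^{-1}\Gamma^*$, and $L$ is selfadjoint on ${\cal H}_\eps$. By
the polar decomposition of $\Gamma$,
\[
s_j(A_0)=(1+{\cal O}(\eps))(\ell_j+s)^{-1/2}\quad\hbox{if }\ell_j<\eps .
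\]
If $\ell_j\ge\eps$, then $\dim{\cal H}_\eps\le j$ and $s_j(A_0)=0$, while
$(\ell_j+s)^{-1/2}\le\eps^{-1/2}$. In both cases, (\ref{AB}) and (\ref{A0})
imply
\[
|(\ell_j+s)^{-1/2}-(w_j+s)^{-1/2}|
\le C\eps\left((\ell_j+s)^{-1/2}+(w_j+s)^{-1/2}\right)+C_\eps .
\]
Multiply by $(\ell_j+s)^{1/2}(w_j+s)^{1/2}$ and let $s\to0$. We get
\[
|\ell_j^{1/2}-w_j^{1/2}|
\le C\eps\left(\ell_j^{1/2}+w_j^{1/2}\right)+C_\eps\ell_j^{1/2}w_j^{1/2}.
\]
If $\min(\ell_j,w_j)\le(\eps/C_\eps)^2$, the last term is at most
$\eps(\ell_j^{1/2}+w_j^{1/2})$. After a change of $\eps$ and $\delta$, this is
(\ref{comp}).

By (\ref{H}) and (\ref{conf}), $W\ge1/(Ch)$ on functions supported outside a
fixed ball. Persson's formula then places the essential spectrum of $W$ above
$1/(Ch)$, so only finitely many $w_j$ are $\le1$. By (\ref{comp}),
$E([0,\delta])$ has finite rank. By (\ref{m2}), the rest of the spectrum of
$L$ lies in $\Re z\ge\delta$. This completes the proof of Theorem \ref{T2}.

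\section{Application to chains of oscillators}

For oscillators coupled to heat baths of equal temperature,
\cite[Section 6]{HHS2} leads to the operator
\begin{equation}\label{chain}
P=y\cdot h\partial_x-(V'(x)-z)\cdot h\partial_y
+\frac\gamma2(-h\partial_z+z-x)\cdot(h\partial_z+z-x)
\end{equation}
on $\R^{3n}$, with $\partial^\beta V={\cal O}(1)$ for $|\beta|\ge2$. Its closure
from the Schwartz space ${\cal S}$ is m-accretive \cite[Section 3]{HHS1}. In
\cite{HHS2}, (\ref{oldthm}) is proved for small $h$ when $U=V-x^2/2$ is a
Morse double well with $|U'|\ge1/C$ near infinity. These restrictions can be
removed.

\begin{theo}\label{T3}
Let $P$ be given by {\rm(\ref{chain})}, with $\partial^\beta V={\cal O}(1)$
for $|\beta|\ge2$. There is $\gamma_*>0$, depending only on $\gamma$ and
$\sup|V''|$, such that for every $h>0$ the conclusions of Theorem
{\rm\ref{T1}} hold for $L=P/h$, with $\gamma$ replaced by $\gamma_*$ (also in
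$M$) and the upper bounds in {\rm(\ref{m1})--(\ref{m3})} multiplied by $3$.
\end{theo}

\begin{proof}
The friction does not act on $y$ directly, so we first transfer the
dissipation from $z$ to $y$, by a time dependent functional of the kind
introduced by H\'erau \cite{He}. Use the variables $Z=(x,y,\zeta)$,
$\zeta=z-x$. Define $a,b$ by (\ref{ab}) with $U$ in place of $V$, and let
$d=(2h)^{-1/2}(h\partial_\zeta+\zeta)$. Then
\[
L=b^*\cdot(a-d)-b\cdot(a-d)^*+\gamma\,d^*\cdot d=\nu+\gamma\,d^*\cdot d,
\]
where $\nu$ is a divergence free vector field whose coefficients have bounded
derivatives of all positive orders. The reflection $J$ in $y$ again satisfies
$L^*=JLJ$.

The semigroup $T_t=e^{-tL}$ preserves ${\cal S}$. Indeed, let ${\cal B}^k$ be
the Hilbert space of $u$ with $Z^\beta\partial^{\beta'}u\in L^2$ for
$|\beta|+|\beta'|\le k$. The commutators of these monomials with $\nu$ and
$d^*\cdot d$ are bounded from ${\cal B}^k$ to $L^2$. So $e^{-t\nu}$ and
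$e^{-t\gamma d^*\cdot d}$ have norm at most $e^{C_kt}$ on ${\cal B}^k$, and
Trotter's product formula gives a bound of the same form for $T_t$.

Let $u\in{\cal S}$, $u(t)=T_tu$, and
$v=(v_1,v_2,v_3)=(du(t),\,t\,bu(t),\,t^2au(t))$. From
\[
dL=Ld+b+\gamma d,\qquad bL=Lb+a-d,\qquad aL=La-U''b,
\]
we get, for $0<t\le1$,
\[
t\partial_tv=-tLv-\left(B+\tfrac12\right)v+{\cal O}(t)v,\qquad
B=\begin{pmatrix}-1/2&1&0\\0&-3/2&1\\0&0&-5/2\end{pmatrix},
\]
where the ${\cal O}(t)$ depends only on $\gamma$ and $\sup|U''|$. The matrix
\[
G=\begin{pmatrix}121&19&0\\19&12&3\\0&3&1\end{pmatrix}
\]
is positive definite, and
$\Re(GBv|v)\ge\norm{v_2}^2+\frac12\norm{v_3}^2-C\norm{v_1}\,\norm v$. Since
$G$ commutes with the accretive operator $L$,
\[
\frac d{dt}\left(C_0\norm{u(t)}^2+t(Gv|v)\right)
\le-2\gamma C_0\norm{v_1}^2-2\Re(GBv|v)+Ct\norm v^2 .
\]
The right hand side is $\le0$ if $C_0$ is large and $t\le t_0$, for some
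$t_0\in(0,1]$. With $D(u)=\norm u^2-\norm{T_{t_0}u}^2$, it follows that
$\norm{bT_{t_0}u}^2\le CD(u)$. As in section 3,
$\norm w^2-(Jw|w)\le2\norm{bw}^2$. Therefore
\begin{equation}\label{obs}
\norm u^2-[u,u]_*\le C_1D(u),\qquad[u,w]_*:=(JT_{t_0}u|T_{t_0}w),
\end{equation}
and this extends to all $u\in L^2$.

Introduce the Hilbert norm
\[
\norm u_*^2=\frac1{1+t_0}\left(\norm u^2+\int_0^{t_0}\norm{T_su}^2ds\right),
\qquad\norm u_*^2\le\norm u^2\le(1+t_0)\norm u_*^2 .
\]
Then $T_t$ is a contraction for $\norm\cdot_*$, and $[\cdot,\cdot]_*$
satisfies (\ref{A1}) with $K=1+t_0$. For $u\in{\cal D}(L)$, (\ref{obs}) gives
\[
2\Re(Lu|u)_*=\frac{2\Re(Lu|u)+D(u)}{1+t_0}
\ge\gamma_*\left(\norm u_*^2-[u,u]_*\right),\quad
\gamma_*=\frac1{C_1(1+t_0)} .
\]
So Theorem \ref{Tabs} applies. Returning to the $L^2$ norm, the total factor
in the bounds is $(1+t_0)^{3/2}<3$.
\end{proof}

\end{document}
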